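\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label={\rm (\alph*)}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
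\newcommand{\tV}{\mathtt V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hotimes}{\mathbin{\hat\otimes}}

\begin{document}

\title{Modular groups of null cuts and the Markov property of the vacuum in Algebraic Quantum Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cA$ be a Poincar\'e covariant net of von Neumann algebras on Minkowski space of dimension at least three, with the Reeh--Schlieder and Bisognano--Wichmann properties. Casini, Test\'e and Torroba have argued that the modular Hamiltonian of a region bounded by a cut of a null plane depends linearly on the cut, so that the vacuum is a Markov state on the null plane. Rigorous results have been limited to free fields.

In this paper, we solve this problem for arbitrary nets. We attach to every cut an algebra built from wedge algebras and show that the modular groups of these algebras are given by one commuting, positive, linear family of null energy operators. No stress tensor is needed. The algebras of the net itself have the Markov property if and only if they satisfy Haag duality for convex polyhedral cuts. The proof uses the Heisenberg group of the null plane, extended by the boosts, and the tensor factorization of its positive energy representations.
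\end{abstract}

\section{Introduction}

Algebraic Quantum Field Theory (AQFT) describes a quantum field by the von Neumann algebras $\cA(\cO)$ of observables in the open regions $\cO$ of Minkowski space (cf.\ \cite{Ha96}). Whenever the vacuum $\Omega$ is cyclic and separating for $\cA(\cO)$, we obtain a modular operator $\Delta$ and a \emph{modular Hamiltonian} $K=-\log\Delta$. There are few regions for which these operators are known. The basic example is the wedge $W_0=\{u>0>v\}$, written in light cone coordinates $(u,v,y)\in\R\times\R\times\R^n$. By the Bisognano--Wichmann Theorem \cite{BW75}, its modular group consists of the boosts $(u,v,y)\mapsto(ru,r^{-1}v,y)$.

The edge of $W_0$ lies in the null plane $\{v=0\}$. If we deform it inside this plane to a \emph{cut} $u=\gamma(y)$, then we obtain a region $W_\gamma$, which in general is not preserved by any one-parameter group of Poincar\'e transformations. Nevertheless, its modular Hamiltonian is expected to be
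\begin{equation}\label{eq:ctt}
K_\gamma=K_0-2\pi P_\gamma,\qquad P_\gamma=\int\gamma(y)\,T_{uu}(u,0,y)\,du\,dy,
\end{equation}
where $T_{uu}$ is a component of the stress tensor. This formula goes back to \cite{Wa12} for free fields and to \cite{FLPW16} for small deformations. It was put forward in general by Casini, Test\'e and Torroba in \cite{CTT17a}. It has three consequences in which the stress tensor no longer appears:
\begin{itemize}
\item The operators $P_\gamma=(K_0-K_\gamma)/2\pi$ commute, depend linearly on $\gamma$, and are positive for $\gamma\ge0$.
\item The modular group of each cut moves all other cuts along the light rays of the null plane.
\item The vacuum has the \emph{Markov property} $K_\gamma+K_\zeta=K_{\max(\gamma,\zeta)}+K_{\min(\gamma,\zeta)}$.
\end{itemize}
The Markov property is the main input of the entropic proof of the $a$-theorem (cf.\ \cite{CTT17b}). All three statements make sense for every net, and the problem is to decide when they are true.

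The paper \cite{CTT17a} also contains an algebraic argument, at the level of rigor of theoretical physics. It starts from the observation, which we use as well, that a cut and a constant cut below it define a half-sided modular inclusion. This observation alone does not suffice, because the generators of two such inclusions in the same algebra need not commute (cf.\ \cite{Ko25} for their relative positions). For conformal field theories, the commutativity of averaged null energy operators has been derived from bounds on the Regge limit in \cite{KKSZ20}. In the operator algebraic setting, the modular groups of null cuts have been determined by Morinelli, Tanimoto and Wegener \cite{MTW22} for the free scalar field. Their proof rests on observables localized on the null plane itself, which are not expected to exist in interacting theories. To our knowledge, no proof for general nets has been available.

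In this paper, we give such a proof. Affine cuts $\ell$ describe wedges $W_\ell$. For a continuous cut $\gamma$ of at most linear growth, we consider the algebra
\[
\cM_\gamma=\bigvee_{\eta\ge\gamma}\ \bigcap_{\ell\le\eta}\cA(W_\ell),
\]
where $\eta$ runs through the convex polyhedral functions. We show that the three statements above \emph{always} hold for the algebras $\cM_\gamma$ (Theorem \ref{thm:main}). Moreover, $\cM_\gamma$ lies between $\cA(W_\gamma)$ and the commutant of the algebra of the causal complement, so that it equals $\cA(W_\gamma)$ whenever Haag duality holds for $W_\gamma$. We also prove a converse: the algebras $\cA(W_\gamma)$ have the Markov property if and only if the net respects finite intersections of the wedges $W_\ell$ (Theorem \ref{thm:markov}). We do not assume that a stress tensor exists, and we do not identify $P_\gamma$ with the integral in \eqref{eq:ctt} when it does.

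Our method comes from Oeh's construction of nets of standard subspaces on non-reductive Lie groups \cite{Oeh22}. There, a positive energy representation is restricted to a Heisenberg group extended by dilations, and is factorized into a multiplicity space and a single irreducible representation. A group $N$ of this kind acts on the null plane. Its Heisenberg subgroup consists of the null translations, the null rotations and the transverse translations. The boost generator acts on these with the eigenvalues $1$, $1$ and $0$, exactly as the Euler element in \cite{Oeh22} does. We thus obtain a factorization
\[
\Omega^\perp\cong\cH_L\hotimes L^2(\R_+\times\R^n)
\]
in which $N$ acts on the second factor. The decisive step is to show that the operator $P_\eta$ of a convex cut is compatible with it, namely that it commutes with the null translations and the null rotations. It then acts geometrically on every wedge $W_\ell$, and hence on intersections of wedges. In the end, all operators $P_\gamma$ are encoded in one spectral measure on $\cH_L$ (Theorem \ref{thm:normal}).

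\subsection*{Contents of the paper}

In Section \ref{sec:setting}, we fix our assumptions, describe the regions $W_\gamma$, and prove the version of the Factorization Theorem that we need.

Section \ref{sec:convex} treats convex polyhedral cuts. Its main result is that their null energy operators commute and are additive (cf.\ Theorem \ref{thm:additive}). The intersection of two wedges with a common light ray, which is the simplest such cut, has been studied in Wiesbrock's theory of modular intersections \cite{Wi98}.

In Section \ref{sec:general}, we pass to differences of convex cuts and then to limits. This leads to the normal form of the operators $P_\gamma$ and to Theorem \ref{thm:main}.

In Section \ref{sec:markov}, we characterize the nets with the Markov property and show by an example that it can fail. The facts from modular theory that we use are stated in Appendix \ref{sec:app}.

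\subsection*{Notation and conventions}

\begin{itemize}
\item Scalar products are linear in the second argument. Selfadjoint operators are said to commute if their spectral projections do. Sums and quotients of commuting operators are formed by the joint functional calculus.
\item For real functions, $\gamma\vee\zeta$ and $\gamma\wedge\zeta$ are the pointwise maximum and minimum, and $\gamma_+:=\gamma\vee0$. For von Neumann algebras, $\vee$ denotes the generated von Neumann algebra.
\item On $\R^n$, we write $|y|$ for the euclidean norm and $\|y\|$ for the maximum norm.
\item If $\Omega$ is cyclic and separating for $\cM$, then we parametrize the modular group multiplicatively by $B_\cM(e^{2\pi t}):=\Delta_\cM^{-it}$.
\end{itemize}

\section{Null planes and their symmetry group}\label{sec:setting}

\subsection{Nets on Minkowski space}

Let $n\ge1$. On Minkowski space $\R^{n+2}$ we use the coordinates $u=x^0+x^1$, $v=x^0-x^1$ and $y\in\R^n$, in which the Lorentzian form is $uv-|y|^2$. For $r>0$, $a\in\R^n$ and an affine function $\ell(y)=c+b\cdot y$, we define Poincar\'e transformations by
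\begin{gather*}
g_\ell(u,v,y):=\big(u+\ell(y)+\tfrac14|b|^2v,\ v,\ y+\tfrac12vb\big),\\
d_r(u,v,y):=(ru,r^{-1}v,y),\qquad t_a(u,v,y):=(u,v,y+a).
\end{gather*}
The boosts $d_r$ commute with the translations $t_a$, and
\begin{equation}\label{eq:group}
g_\ell g_{\ell'}=g_{\ell+\ell'},\qquad d_rg_\ell d_r^{-1}=g_{r\ell},\qquad t_ag_\ell t_a^{-1}=g_{\ell(\cdot-a)}.
\end{equation}
Hence, the $g_\ell$ and $t_a$ generate a Heisenberg group of dimension $2n+1$. We denote its extension by the boosts by $N$.

Throughout the paper, $\cO\mapsto\cA(\cO)$ assigns von Neumann algebras on a separable Hilbert space $\cH$ with $\dim\cH>1$ to the open subsets of $\R^{n+2}$. We assume the following:
\begin{enumerate}[label=(A\arabic*)]
\item $\cA(\cO)$ is generated by the algebras $\cA(D)$ of the double cones $D$ with $\overline D\subset\cO$. In particular, the net is isotone.
\item There is a strongly continuous unitary representation $U$ of the proper orthochronous Poincar\'e group with $U(g)\cA(\cO)U(g)^*=\cA(g\cO)$ which satisfies the spectrum condition. It fixes a unit vector $\Omega$, which spans the space of translation invariant vectors.
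\item $\Omega$ is cyclic for $\cA(\cO)$ if $\cO\ne\emptyset$.
\item For $W_0=\{u>0>v\}$, we have $\cA(W_0)'=\cA(-W_0)$ and $B_{\cA(W_0)}(r)=U(d_r)$.
\end{enumerate}
These are the usual properties of a net of observables generated by Wightman fields (cf.\ \cite{BW75}, \cite{Ha96}). We write $B(r):=U(d_r)$, and $J$ for the modular conjugation of $\cA(W_0)$.

\subsection{Cuts}

\begin{definition}
(1) A \emph{cut} is a continuous function $\gamma:\R^n\to\R$ for which $\gamma(y)/(1+|y|)$ is bounded. We denote the space of cuts by $\cC$. The letter $\ell$ always stands for an affine function.

(2) $\cK$ is the set of maxima of finitely many affine functions. Its elements are called \emph{convex polyhedral}. We write $\cK_0$ for the set of those $\eta\in\cK$ which satisfy $\eta(y)\ge\varepsilon(1+|y|)$ for some $\varepsilon>0$.

(3) We set $\cL:=\cK-\cK$. This is a vector lattice because $(\eta_1-\eta_2)_+=\eta_1\vee\eta_2-\eta_2$. Adding a large multiple of $1+\|y\|$ to both terms shows that $\cL=\cK_0-\cK_0$. The countable set $\cL_\Q$ is defined in the same way with rational coefficients.
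\end{definition}

For a point $x=(u,v,y)$ with $v\ne0$, let
\[
q_x(y'):=u-\frac{|y'-y|^2}{v}.
\]
If $v<0$, then $(u',0,y')$ lies in the causal future of $x$ if and only if $u'\ge q_x(y')$. If $v>0$, then it lies in the causal past of $x$ if and only if $u'\le q_x(y')$. The regions on the two sides of a cut $\gamma$ are therefore the non-empty open sets
\[
W_\gamma:=\{x: v<0,\ q_x>\gamma\text{ on }\R^n\}\quad\text{and}\quad W_\gamma':=\{x:v>0,\ q_x<\gamma\text{ on }\R^n\}.
\]
They are causal complements of each other. We have $W_0'=-W_0$ and $W_{\gamma\vee\zeta}=W_\gamma\cap W_\zeta$. The group $N$ acts by
\[
g_\ell W_\gamma=W_{\gamma+\ell},\qquad d_rW_\gamma=W_{r\gamma},\qquad t_aW_\gamma=W_{\gamma(\cdot-a)},
\]
and likewise on the $W'_\gamma$. In particular, $W_\ell=g_\ell W_0$ is a wedge and $\cA(W_\ell')=\cA(W_\ell)'$.

\begin{definition}\label{def:M}
For $\eta\in\cK$ and $\gamma\in\cC$, we set
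\[
\cM_\eta:=\bigcap_{\ell\le\eta}\cA(W_\ell)\quad\text{and}\quad\cM_\gamma:=\bigvee_{\eta\in\cK,\ \eta\ge\gamma}\cM_\eta.
\]
The two formulas agree on $\cK$ because $\cM_\eta$ decreases as $\eta$ increases. We have $\cM_\ell=\cA(W_\ell)$.
\end{definition}

We need two approximation lemmas. For $k\in\N$, let $\rho_k(y):=(\|y\|-k)_+$, which is an element of $\cK\cap\cL_\Q$.

\begin{lem}\label{lem:cones}
Let $D$ be a double cone and $\gamma\in\cC$.
\begin{enumerate}
\item If $\overline D\subset W_\gamma$, then $D\subset W_\eta$ for some $\eta\in\cK$ with $\eta\ge\gamma$.
\item If $\overline D\subset W'_\gamma$, then $D\subset W'_{-\eta}$ for some $\eta\in\cK$ with $-\eta\le\gamma$.
\item If $\overline D\subset W_0$, then $D\subset W_{\rho_k}$ for all large $k$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $x$ be the past vertex of $D$, so that $q_{x'}\ge q_x$ for all $x'\in D$. Since $q_x$ grows quadratically, we have $q_x-\gamma\ge2\varepsilon$ for some $\varepsilon>0$. Let $\eta_k$ be the maximum of the tangent planes of $q_x-\varepsilon$ at the first $k$ points of a dense sequence. The slopes of these planes are dense in $\R^n$, so some $\eta_k$ dominates $\gamma$ outside a ball. On this ball, $\eta_k$ increases uniformly to $q_x-\varepsilon$ by Dini's Theorem. Hence $\gamma\le\eta_k<q_x$ for large $k$.

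(b) follows from (a) by the reflection $(u,v,y)\mapsto(-u,-v,y)$.

(c) With $x$ as in (a), the function $q_x$ is positive and exceeds $\|y\|$ outside a bounded set. Thus $q_x>\rho_k$ for large $k$.
\end{proof}

\begin{lem}\label{lem:approx}
For every $\gamma\in\cC$, there exist $C\in\N$ and $\gamma_k\in\cL_\Q$ such that
\[
|\gamma-\gamma_k|\le\delta_k:=\tfrac1k+C\rho_k\quad\text{for all }k\in\N.
\]
\end{lem}
\begin{proof}
Choose $c\in\N$ with $|\gamma|\le\tau:=c(1+\|y\|)$. By the lattice version of the Stone--Weierstra\ss{} Theorem, there is a $\beta\in\cL_\Q$ with $|\gamma-\beta|\le1/k$ on the cube $\|y\|\le2k$. Then $\gamma_k:=(\beta\wedge\tau)\vee(-\tau)$ satisfies the same estimate on the cube. Outside the cube, we have $|\gamma-\gamma_k|\le2\tau\le6c\rho_k$.
\end{proof}

\subsection{A factorization theorem}

The group $N$ has an irreducible unitary representation $\nu$ on $\cH_\nu:=L^2(\R_+\times\R^n,\frac{dp}{p}\,dy)$, given by
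\begin{gather*}
(\nu(g_\ell)f)(p,y)=e^{ip\ell(y)}f(p,y),\\
(\nu(d_r)f)(p,y)=f(rp,y),\qquad(\nu(t_a)f)(p,y)=f(p,y-a).
\end{gather*}
The next result is the counterpart for $N$ of the Factorization Theorem in \cite{Oeh22}. That theorem is stated for the isotropic dilations of the Heisenberg group, so we include a proof. Let $\cH^\circ:=\Omega^\perp$.

\begin{thm}\label{thm:factor}
There exists a Hilbert space $\cH_L$ such that $\cH^\circ\cong\cH_L\hotimes\cH_\nu$ and $U(g)=1\otimes\nu(g)$ for $g\in N$. In particular, every bounded operator on $\cH^\circ$ commuting with $U(N)$ is of the form $A\otimes1$.
\end{thm}
\begin{proof}
For $\ell(y)=c+b\cdot y$, we write $U(g_\ell)=e^{i(cP+b\cdot G)}$ with commuting selfadjoint operators $P,G_1,\dots,G_n$. The spectrum condition gives $P\ge0$.

Let $F$ be the spectral measure of the translations. Then $\ker P$ is the range of $F(R\cup\{0\})$ for an open lightlike ray $R$. Since $n\ge1$, there are Lorentz transformations $\Lambda$ arbitrarily close to the identity with $\Lambda R\cap R=\emptyset$. For these, $U(\Lambda)F(R)U(\Lambda)^*$ is orthogonal to $F(R)$. By strong continuity, $F(R)=0$, and hence $\ker P=\C\Omega$.

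On $\cH^\circ$, we can thus form $\log P$ and $Y:=G/P$. By \eqref{eq:group}, conjugation with $B(r)$ sends $(\log P,Y)$ to $(\log P+\log r,Y)$, and conjugation with $U(t_a)$ sends it to $(\log P,Y-a)$. These are the Weyl relations for $n+1$ degrees of freedom. The claim now follows from the Stone--von Neumann Theorem and Schur's Lemma.
\end{proof}

We keep the notation $P$ and $Y$ for the operators of multiplication by $p$ and $y$.

\section{Modular groups of convex cuts}\label{sec:convex}

For $\eta\in\cK$, Definition \ref{def:M} and covariance give
\begin{equation}\label{eq:cov}
U(g_\ell)\cM_\eta U(g_\ell)^*=\cM_{\eta+\ell},\qquad B(r)\cM_\eta B(r)^*=\cM_{r\eta}.
\end{equation}
The algebra $\cM_\eta$ contains $\cA(W_\eta)$ and is contained in a wedge algebra, so $\Omega$ is cyclic and separating for it. We write $B_\eta$ for its modular group. For a wedge, (A4) yields
\begin{equation}\label{eq:Bell}
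B_\ell(r)=U(g_\ell)B(r)U(g_\ell)^*=U(g_{(1-r)\ell})B(r).
\end{equation}

\begin{lem}\label{lem:hsmi}
If $\eta\in\cK$ and $\ell\le\eta$, then $\cM_\eta\subset\cM_\ell$ is a half-sided modular inclusion.
\end{lem}
\begin{proof}
By \eqref{eq:cov} and \eqref{eq:Bell}, we have $B_\ell(r)\cM_\eta B_\ell(r)^*=\cM_{\eta+(r-1)(\eta-\ell)}$. For $r\ge1$, this algebra is contained in $\cM_\eta$.
\end{proof}

For $\eta\in\cK_0$, let $T_\eta$ be the one-parameter group that Theorem \ref{thm:wiesbrock} associates with $\cM_\eta\subset\cM_0$. It is determined by
\begin{equation}\label{eq:Teta}
B_\eta(r)=T_\eta(1-r)B(r)\quad\text{for }r>0.
\end{equation}
Conjugating this relation with $B(s)$ and $U(t_a)$ shows that
\begin{equation}\label{eq:hom}
T_{s\eta}(t)=T_\eta(st)\quad\text{for }s>0,\qquad T_{\eta(\cdot-a)}(t)=U(t_a)T_\eta(t)U(t_a)^*.
\end{equation}

\begin{prop}\label{prop:commute}
For $\eta\in\cK_0$, the group $T_\eta$ commutes with $U(g_\ell)$ for every affine function $\ell$. If also $\eta+\ell\in\cK_0$, then $T_{\eta+\ell}(t)=T_\eta(t)U(g_{t\ell})$.
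\end{prop}
\begin{proof}
Suppose first that $\ell\le\eta$, and let $S$ be the one-parameter group of the inclusion $\cM_\eta\subset\cM_\ell$ from Lemma \ref{lem:hsmi}. For $t=1-r<1$, we obtain from \eqref{eq:Bell} and \eqref{eq:Teta} that
\[
S(t)=B_\eta(r)B_\ell(r)^*=T_\eta(t)U(g_{-t\ell}).
\]
By Lemma \ref{lem:two}, $T_\eta$ commutes with $U(g_{t\ell})$ for all $t\in\R$. Since $\eta\ge\varepsilon(1+|y|)$, every affine function has a non-zero multiple which lies below $\eta$. This proves the first claim. It follows that
\[
B_{\eta+\ell}(r)=U(g_\ell)T_\eta(1-r)B(r)U(g_{-\ell})=T_\eta(1-r)U(g_{(1-r)\ell})B(r),
\]
which gives the second claim.
\end{proof}

\begin{prop}\label{prop:geometric}
For $\eta\in\cK_0$ and $\zeta\in\cK$, we have $T_\eta(1)\cM_\zeta T_\eta(-1)=\cM_{\zeta+\eta}$.
\end{prop}
\begin{proof}
For $\zeta=0$, this is part of Theorem \ref{thm:wiesbrock}. For affine $\zeta$, it then follows from Proposition \ref{prop:commute} and \eqref{eq:cov}. For general $\zeta$, we obtain
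\[
T_\eta(1)\cM_\zeta T_\eta(-1)=\bigcap_{\ell\le\zeta}\cM_{\ell+\eta}=\bigcap_{\ell\le\zeta}\ \bigcap_{\ell'\le\eta}\cM_{\ell+\ell'}.
\]
It remains to see that every affine $\ell''\le\zeta+\eta$ is such a sum $\ell+\ell'$. The concave function $\ell''-\eta$ lies below the convex function $\zeta$. By the Hahn--Banach Theorem, there is an affine function with $\ell''-\eta\le\ell\le\zeta$. Then $\ell':=\ell''-\ell\le\eta$.
\end{proof}

\begin{thm}\label{thm:additive}
For $\eta,\zeta\in\cK_0$, the groups $T_\eta$ and $T_\zeta$ commute, and $T_{\zeta+\eta}(t)=T_\zeta(t)T_\eta(t)$ for all $t\in\R$.
\end{thm}
\begin{proof}
Since $T_\eta(1)$ fixes $\Omega$, Proposition \ref{prop:geometric} implies that
\[
B_{\zeta+\eta}(r)=T_\eta(1)B_\zeta(r)T_\eta(-1)=T_\eta(1)T_\zeta(1-r)T_\eta(-r)B(r).
\]
In terms of the one-parameter group $S(t):=T_\eta(1)T_\zeta(t)T_\eta(-1)$, this reads
\[
T_{\zeta+\eta}(t)=S(t)T_\eta(t)\quad\text{for }t<1.
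\]
By Lemma \ref{lem:two}, $S$ commutes with $T_\eta$. Therefore $T_\zeta(t)=T_\eta(-1)S(t)T_\eta(1)=S(t)$, and both claims follow.
\end{proof}

\section{Modular groups of general cuts}\label{sec:general}

\subsection{Differences of convex cuts}

For $\gamma=\eta_1-\eta_2\in\cL$ with $\eta_1,\eta_2\in\cK_0$, we define
\[
T(\gamma):=T_{\eta_1}(1)T_{\eta_2}(-1).
\]
By Theorem \ref{thm:additive}, this does not depend on the decomposition. By \eqref{eq:hom}, $s\mapsto T(s\gamma)$ is a strongly continuous one-parameter group. We write $T(s\gamma)=e^{isP_\gamma}$. The results of Section \ref{sec:convex} and Theorem \ref{thm:wiesbrock} give
\begin{equation}\label{eq:rel}
\begin{gathered}
T(\gamma+\zeta)=T(\gamma)T(\zeta),\qquad T(\gamma)\Omega=\Omega,\qquad T(\ell)=U(g_\ell),\\
B(r)T(\gamma)B(r)^*=T(r\gamma),\qquad JT(\gamma)J=T(-\gamma),\\
U(t_a)T(\gamma)U(t_a)^*=T(\gamma(\cdot-a)).
\end{gathered}
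\end{equation}
We consider the algebras
\begin{equation}\label{eq:N}
\cN_\gamma:=T(\gamma)\cM_0T(\gamma)^*.
\end{equation}
For $\zeta\in\cK$, we have $\cN_\zeta=\cM_\zeta$. Indeed, choose $\eta\in\cK_0$ with $\zeta+\eta\in\cK_0$. Then $\cN_\zeta=T_\eta(-1)\cM_{\zeta+\eta}T_\eta(1)=\cM_\zeta$ by Proposition \ref{prop:geometric}.

\begin{lem}\label{lem:positive}
If $\gamma\in\cL$ and $\gamma\ge0$, then $\cN_\gamma\subset\cN_0$ and $P_\gamma\ge0$.
\end{lem}
\begin{proof}
Write $\gamma=\eta_1-\eta_2$ with $\eta_1,\eta_2\in\cK_0$. Then $\cM_{\eta_1}\subset\cM_{\eta_2}$, and conjugation with $T(-\eta_2)$ gives $\cN_\gamma\subset\cN_0$. For $r\ge1$, we apply this to $(r-1)\gamma$ and obtain $B(r)\cN_\gamma B(r)^*=\cN_{r\gamma}\subset\cN_\gamma$. So the inclusion is half-sided modular. The modular group of $\cN_\gamma$ is
\begin{equation}\label{eq:BN}
T(\gamma)B(r)T(-\gamma)=T((1-r)\gamma)B(r).
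\end{equation}
Hence, $s\mapsto T(s\gamma)$ is the group from Theorem \ref{thm:wiesbrock}, and its generator is positive.
\end{proof}

\subsection{The normal form}

Since $\cH$ is separable, the abelian von Neumann algebra generated by the operators $T(\gamma)|_{\cH^\circ}$, $\gamma\in\cL$, can be identified with $L^\infty(Z)$ for a probability space $Z$. Each $P_\gamma$ then becomes a measurable real function on $Z$. The function $P=P_1$ is positive almost everywhere, and we set
\[
X_\gamma:=P_\gamma/P.
\]
The map $\gamma\mapsto X_\gamma$ is linear and positive, and $X_1=1$. The next lemma says that no null energy sits at transverse infinity.

\begin{lem}\label{lem:tight}
We have $X_{\rho_k}\to0$ almost everywhere.
\end{lem}
\begin{proof}
The functions $X_{\rho_k}$ decrease to some $X\ge0$. Thus $T(s\rho_k)$ converges strongly to a one-parameter group $S(s)$, which fixes $\Omega$ and equals $e^{isPX}$ on $\cH^\circ$. In the limit, we obtain $B(r)S(s)B(r)^*=S(rs)$ and $S(1)\cM_0S(-1)\subset\cM_0$.

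Let $D$ be a double cone with $\overline D\subset W_0$. By Lemma \ref{lem:cones}(c), we have $\cA(D)\subset\cM_{\rho_k}$ for large $k$, that is, $T(-\rho_k)\cA(D)T(\rho_k)\subset\cM_0$. Passing to the limit and using (A1), we find $S(-1)\cM_0S(1)\subset\cM_0$.

So $S(1)$ normalizes $\cM_0$ and fixes $\Omega$. It therefore commutes with $B(r)$, which means that $S(r)=S(1)$ for all $r>0$. Hence $S$ is trivial and $X=0$.
\end{proof}

Let $\cP$ be the set of Borel probability measures $\mu$ on $\R^n$ with finite first moment. We write $\mu(\gamma):=\int\gamma\,d\mu$ and endow $\cP$ with the $\sigma$-algebra generated by the maps $\mu\mapsto\mu(\gamma)$, $\gamma\in\cC$. Let $\cP_0\subset\cP$ be the subset of measures with barycenter $0$.

\begin{lem}\label{lem:measure}
There is a measurable map $Z\to\cP$, $z\mapsto\mu_z$, such that, for each $\gamma\in\cL$, we have $X_\gamma(z)=\mu_z(\gamma)$ almost everywhere.
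\end{lem}
\begin{proof}
Since $\cL_\Q$ is countable, we may remove a null set from $Z$ so that, for every $z$, the functional $I_z(\gamma):=X_\gamma(z)$ on $\cL_\Q$ is $\Q$-linear and positive, with $I_z(1)=1$ and $I_z(\rho_k)\to0$.

For $\gamma\in\cC$, choose $\gamma_k$ and $\delta_k$ as in Lemma \ref{lem:approx}. We have $|\gamma_k-\gamma_j|\le\delta_k+\delta_j$ and $I_z(\delta_k)\to0$. Hence $I_z(\gamma):=\lim_kI_z(\gamma_k)$ exists and does not depend on the choices. This extends $I_z$ to a positive linear functional on $\cC$, and $z\mapsto I_z(\gamma)$ is measurable. For $\gamma\in\cL$, the estimate $|X_\gamma-X_{\gamma_k}|\le X_{\delta_k}$ shows that $X_\gamma(z)=I_z(\gamma)$ almost everywhere.

By the Riesz Representation Theorem, $I_z$ is given on $C_c(\R^n)$ by a Radon measure $\mu_z$. Let $\chi_k\in C_c(\R^n)$ be an increasing sequence with $0\le\chi_k\le1$ and $\chi_k=1$ for $\|y\|\le2k$. For $0\le\gamma\in\cC$, we have $0\le\gamma-\chi_k\gamma\le C\rho_k$ with $C$ independent of $k$. Therefore $I_z(\gamma)=\lim_k\mu_z(\chi_k\gamma)=\mu_z(\gamma)$. In particular, $\mu_z\in\cP$.
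\end{proof}

We now extend our definitions to all $\gamma\in\cC$. We set $X_\gamma(z):=\mu_z(\gamma)$, and we let $P_\gamma:=PX_\gamma$ on $\cH^\circ$ and $P_\gamma\Omega:=0$. We put $T(\gamma):=e^{iP_\gamma}$ and define $\cN_\gamma$ by \eqref{eq:N}. By dominated convergence,
\begin{equation}\label{eq:cont}
T(\zeta_k)\to T(\zeta)\text{ strongly if }\zeta_k\to\zeta\text{ pointwise and }|\zeta_k|\le c(1+|y|)\text{ for all }k.
\end{equation}
This applies to the functions $\gamma_k\pm\delta_k\in\cL$ from Lemma \ref{lem:approx}, which approximate $\gamma$ from above and from below. It follows that \eqref{eq:rel}, \eqref{eq:BN} and Lemma \ref{lem:positive} hold on all of $\cC$. In particular,
\begin{equation}\label{eq:mono}
\cN_\gamma\subset\cN_\zeta\quad\text{for }\gamma\ge\zeta,\qquad\text{and}\qquad J\cN_\gamma J=\cN_{-\gamma}'.
\end{equation}

\begin{thm}\label{thm:normal}
There exists a spectral measure $E_L$ on $\cP_0$, acting on the multiplicity space $\cH_L$ of {\rm Theorem \ref{thm:factor}}, with the following property. For every $\gamma\in\cC$, the restriction of $P_\gamma$ to $\cH^\circ\cong\cH_L\hotimes\cH_\nu$ is the function
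\[
(\mu,p,y)\mapsto p\int_{\R^n}\gamma(y+y')\,d\mu(y')
\]
of the commuting objects $E_L\otimes1$, $P$ and $Y$.
\end{thm}
\begin{proof}
Let $E$ be the image of the spectral measure of $Z$ under $z\mapsto\mu_z$. Since $T(\ell)=U(g_\ell)$, the barycenter of $\mu_z$ is $Y(z)$. By \eqref{eq:rel}, the operators $X_\gamma$ commute with $U(g_\ell)$ and $B(r)$, and hence so does $E$. Conjugation with $U(t_a)$ maps $X_\gamma$ to $X_{\gamma(\cdot-a)}$, so it transforms $E$ by a translation of the measures $\mu$.

The map $\cP\to\cP_0$ which moves the barycenter of a measure to $0$ is invariant under translations. Thus the image of $E$ under this map commutes with $U(N)$. By Theorem \ref{thm:factor}, it is of the form $E_L\otimes1$. The formula follows because $\mu_z$ is the translate by $Y(z)$ of its centered version.
\end{proof}

\begin{rem}
The measure $\mu$ describes how the null momentum $p$ of a state is distributed around its transverse center $y$. In the parton model, such distributions are known as impact parameter distributions (cf.\ \cite{So77}, \cite{Bu03}). Theorem \ref{thm:normal} shows that they are observables in every net satisfying (A1)--(A4).
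\end{rem}

\subsection{Intersections}

\begin{lem}\label{lem:convexity}
For $\gamma,\zeta\in\cC$ and $0\le s\le1$, we have $\cN_\gamma\cap\cN_\zeta\subset\cN_{s\gamma+(1-s)\zeta}$.
\end{lem}
\begin{proof}
After conjugating with $T(-\zeta)$, we may assume that $\zeta=0$. Let $\tV$ be the standard subspace of $\cM_0$, and let $A\in\cN_\gamma\cap\cN_0$ be selfadjoint. Then $A\Omega\in\tV\cap T(\gamma)\tV$. By \eqref{eq:rel} and Lemma \ref{lem:std}, $A\Omega$ lies in $T(s\gamma)\tV$, which is the standard subspace of $\cN_{s\gamma}$. Therefore
\begin{equation}\label{eq:real}
\la A\Omega,C\Omega\ra=\la C^*\Omega,A\Omega\ra\quad\text{for all }C\in\cN_{s\gamma}'.
\end{equation}
The algebra $\cR:=\cN_{\gamma\wedge0}$ contains both $A$ and $\cN_{s\gamma}$, and $\Omega$ is cyclic for $\cR'$. Let $C_1,C_2\in\cR'$ and $C_0\in\cN_{s\gamma}'$. For $C=C_1^*C_0C_2$, equation \eqref{eq:real} becomes
\[
\la C_1\Omega,AC_0C_2\Omega\ra=\la C_1\Omega,C_0AC_2\Omega\ra.
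\]
Hence $A$ commutes with $C_0$, that is, $A\in\cN_{s\gamma}$.
\end{proof}

\begin{prop}\label{prop:lattice}
For $\gamma,\zeta\in\cC$, we have
\[
\cN_\gamma\cap\cN_\zeta=\cN_{\gamma\vee\zeta},\qquad\cN_\gamma\vee\cN_\zeta=\cN_{\gamma\wedge\zeta},\qquad\cN_\gamma=\cM_\gamma.
\]
\end{prop}
\begin{proof}
In the first identity, the inclusion $\supset$ follows from \eqref{eq:mono}. We prove the other inclusion in three steps.

Let $\eta_1,\eta_2\in\cK$ and $\ell\le\eta_1\vee\eta_2$. The convex functions $\eta_1-\ell$ and $\eta_2-\ell$ are nowhere both negative. Hence some convex combination of them is non-negative (cf.\ \cite[Thm.\ 21.1]{Ro70}), that is, $\ell\le s\eta_1+(1-s)\eta_2$ for some $s\in[0,1]$. Lemma \ref{lem:convexity} gives $\cN_{\eta_1}\cap\cN_{\eta_2}\subset\cM_\ell$. Intersecting over all such $\ell$, we obtain $\cN_{\eta_1}\cap\cN_{\eta_2}\subset\cN_{\eta_1\vee\eta_2}$.

Conjugation with $T(-\eta_2)$ now shows that $\cN_\beta\cap\cN_0\subset\cN_{\beta_+}$ for all $\beta=\eta_1-\eta_2\in\cL$.

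Finally, let $\gamma\in\cC$ and $A\in\cN_\gamma\cap\cN_0$, and set $\beta_k:=\gamma_k-\delta_k\le\gamma$. Then $A\in\cN_{\beta_k}\cap\cN_0$, so that $T((\beta_k)_+)^*A\,T((\beta_k)_+)\in\cM_0$. By \eqref{eq:cont}, we conclude that $A\in\cN_{\gamma_+}$. This proves the first identity for $\zeta=0$, and conjugation with $T(\zeta)$ gives the general case.

The second identity follows from the first by taking commutants and using $J\cN_\gamma J=\cN_{-\gamma}'$.

For the third, note that $\cM_\gamma\subset\cN_\gamma$ by \eqref{eq:mono}. Let $\beta\in\cL$ with $\beta\ge\gamma$. We can write $\beta=\eta-\max_j\ell_j=\min_j(\eta-\ell_j)$ with $\eta\in\cK$. The second identity gives $\cN_\beta=\bigvee_j\cM_{\eta-\ell_j}\subset\cM_\gamma$. We apply this to $\beta=\gamma_k+\delta_k$. By \eqref{eq:cont}, every element of $\cN_\gamma$ is a strong limit of elements of the algebras $\cN_{\gamma_k+\delta_k}$. Hence $\cN_\gamma\subset\cM_\gamma$.
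\end{proof}

\subsection{The general case}

We can now prove our main theorem.

\begin{thm}\label{thm:main}
Let $\cA$ be a net satisfying {\rm (A1)--(A4)}, and let $\cM_\gamma$, $\gamma\in\cC$, be the algebras from {\rm Definition \ref{def:M}}. There exists a unique family $(P_\gamma)_{\gamma\in\cC}$ of commuting selfadjoint operators annihilating $\Omega$ such that the following holds for $T(\gamma)=e^{iP_\gamma}$ and all $\gamma,\zeta\in\cC$:
\begin{enumerate}
\item The map $\gamma\mapsto P_\gamma$ is linear, we have $P_\gamma\ge0$ for $\gamma\ge0$, and $T(\ell)=U(g_\ell)$.
\item $T(\gamma)\cM_\zeta T(\gamma)^*=\cM_{\zeta+\gamma}$.
\item $\Omega$ is cyclic and separating for $\cM_\gamma$, and the modular objects are
\[
\Delta_\gamma^{-it}=T\big((1-e^{2\pi t})\gamma\big)\,U(d_{e^{2\pi t}}),\qquad J_\gamma=T(2\gamma)J.
\]
In particular, $\Delta_\gamma^{-it}\cM_\zeta\Delta_\gamma^{it}=\cM_{\gamma+e^{2\pi t}(\zeta-\gamma)}$.
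\item $\cM_\gamma\cap\cM_\zeta=\cM_{\gamma\vee\zeta}$ and $\cM_\gamma\vee\cM_\zeta=\cM_{\gamma\wedge\zeta}$. Moreover, $\cM_\gamma\subset\cM_\zeta$ if and only if $\gamma\ge\zeta$.
\item $\cA(W_\gamma)\subset\cM_\gamma\subset\cA(W_\gamma')'$. For $\gamma\in\cK$, the second inclusion is an equality.
\end{enumerate}
\end{thm}
\begin{proof}
We take the operators constructed above. By Proposition \ref{prop:lattice}, we have $\cM_\gamma=T(\gamma)\cM_0T(\gamma)^*$. Thus (a), (b) and (c) follow from \eqref{eq:rel}, \eqref{eq:BN} and Lemma \ref{lem:measure}. The formula for $\Delta_\gamma$ and linearity determine $P_\gamma$, which gives uniqueness.

(d) In view of Proposition \ref{prop:lattice}, \eqref{eq:mono} and (b), it remains to show that $\cM_\gamma\subset\cM_0$ implies $\gamma\ge0$. In this case, $\cM_{\gamma_+}=\cM_\gamma\cap\cM_0=\cM_\gamma$. With $\beta:=\gamma_+-\gamma\ge0$, the operator $T(\beta)$ therefore normalizes $\cM_0$. It then commutes with $B(r)$, so that $T(r\beta)=T(\beta)$ for all $r>0$ and $P_\beta=0$. By Theorem \ref{thm:normal}, there is a $\mu\in\cP_0$ with $\int\beta(y+y')\,d\mu(y')=0$ for almost all $y$. Integration over $y$ shows that $\beta=0$.

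(e) Let $D$ be a double cone with $\overline D\subset W_\gamma$, and choose $\eta$ as in Lemma \ref{lem:cones}(a). Then $\cA(D)\subset\cM_\eta\subset\cM_\gamma$. If $\overline D\subset W_\gamma'$, choose $\eta$ as in Lemma \ref{lem:cones}(b). Then $D\subset W'_{-\ell}$ for all $\ell\le\eta$, and \eqref{eq:mono} gives
\[
\cA(D)\subset\bigcap_{\ell\le\eta}\cM_{-\ell}'=J\cM_\eta J=\cM_{-\eta}'\subset\cM_\gamma'.
\]
Both inclusions now follow from (A1). For $\gamma\in\cK$, the algebra $\cM_\gamma'$ is generated by the $\cA(W_\ell')$ with $\ell\le\gamma$, and these are contained in $\cA(W_\gamma')$.
\end{proof}

\begin{rem}
The operators $T(s\gamma)B(r)$ form a unitary representation of the $ax+b$-group. On its smooth vectors, the derivative of (c) at $t=0$ is the relation $K_\gamma=K_0-2\pi P_\gamma$ from \eqref{eq:ctt}.
\end{rem}

\section{The Markov property}\label{sec:markov}

\begin{definition}
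Let $(\cR_\gamma)_{\gamma\in\cC}$ be von Neumann algebras for which $\Omega$ is cyclic and separating, with modular operators $\Delta_\gamma$. We say that this family has the \emph{Markov property} if
\begin{equation}\label{eq:markov}
\Delta_\gamma^{it}\,\Delta_{\gamma\wedge\zeta}^{-it}=\Delta_{\gamma\vee\zeta}^{it}\,\Delta_\zeta^{-it}\quad\text{for all }\gamma,\zeta\in\cC,\ t\in\R.
\end{equation}
This is the integrated form of $K_\gamma+K_\zeta=K_{\gamma\vee\zeta}+K_{\gamma\wedge\zeta}$.
\end{definition}

By (A3) and Theorem \ref{thm:main}(e), the definition applies to the algebras $\cA(W_\gamma)$ as well as to the $\cM_\gamma$.

\begin{thm}\label{thm:markov}
The family $(\cM_\gamma)_{\gamma\in\cC}$ always has the Markov property. For the algebras of the net itself, the following are equivalent:
\begin{enumerate}
\item The family $(\cA(W_\gamma))_{\gamma\in\cC}$ has the Markov property.
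\item Haag duality $\cA(W_\eta)=\cA(W_\eta')'$ holds for all $\eta\in\cK$.
\item $\cA(W_{\ell_1}\cap\dots\cap W_{\ell_k})=\cA(W_{\ell_1})\cap\dots\cap\cA(W_{\ell_k})$ for all affine $\ell_1,\dots,\ell_k$.
\item $\cA(W_\gamma)=\cM_\gamma$ for all $\gamma\in\cC$.
\end{enumerate}
\end{thm}
\begin{proof}
For the family $(\cM_\gamma)$, Theorem \ref{thm:main}(c) shows that the two sides of \eqref{eq:markov} are $T((1-e^{-2\pi t})\beta)$ with $\beta=\gamma-\gamma\wedge\zeta$ and $\beta=\gamma\vee\zeta-\zeta$, respectively. These functions coincide. This proves the first claim and (d) $\Rightarrow$ (a).

Let $\cS$ be the set of cuts $\gamma$ with $\cA(W_\gamma)=\cM_\gamma$. By Theorem \ref{thm:main}(d),(e), each of the conditions (b) and (c) says that $\cK\subset\cS$. If this holds, then
\[
\cM_\gamma=\bigvee_{\eta\in\cK,\ \eta\ge\gamma}\cA(W_\eta)\subset\cA(W_\gamma)
\]
for every cut $\gamma$, so that $\cS=\cC$. Hence (b), (c) and (d) are equivalent.

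Suppose that (a) holds, and let $\gamma,\zeta\in\cS$. Then $\cA(W_{\gamma\wedge\zeta})$ contains $\cM_\gamma\vee\cM_\zeta=\cM_{\gamma\wedge\zeta}$, so that $\gamma\wedge\zeta\in\cS$. We now compare \eqref{eq:markov} for the two families. Three of the four modular operators agree, and hence $\cA(W_{\gamma\vee\zeta})\subset\cM_{\gamma\vee\zeta}$ have the same modular group. By Theorem \ref{thm:takesaki}, we get $\gamma\vee\zeta\in\cS$. Since $\cS$ contains the affine functions, it contains $\cK$.
\end{proof}

In the following examples, $\cR(H)$ denotes the second quantization algebra of a closed real subspace $H$ of a one-particle space. The map $\cR$ is injective and preserves intersections (cf.\ \cite{Ar63}).

\begin{example}\label{ex:free}
For the massive free scalar field, the one-particle space is $\cH_\nu$ as a representation of $N$. Let $\tV\subset\cH_\nu$ be the standard subspace of $W_0$, and set $\tV_\gamma:=e^{ip\gamma(y)}\tV$. Lemma \ref{lem:std} gives
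\begin{equation}\label{eq:onep}
\tV_\gamma\cap\tV_\zeta=\tV_{\gamma\vee\zeta}.
\end{equation}
Hence $\cM_\eta=\cR(\tV_\eta)$ for $\eta\in\cK$. By linearity and \eqref{eq:cont}, $T(\gamma)$ is the second quantization of $e^{ip\gamma(y)}$ for every cut, in agreement with \cite{MTW22}. On the $k$-particle space, the data of Theorem \ref{thm:normal} are
\[
p=\sum_{j=1}^kp_j,\qquad y=\sum_{j=1}^k\frac{p_j}{p}\,y_j,\qquad\mu=\sum_{j=1}^k\frac{p_j}{p}\,\delta_{y_j-y}.
\]
\end{example}

\begin{example}
The conditions of Theorem \ref{thm:markov} do not follow from (A1)--(A4). Consider the massive free scalar field in one more dimension, with transverse coordinates $(y,z)\in\R^n\times\R$, one-particle space $\fh$, and subspaces $\tV_\gamma\subset\fh$ as in Example \ref{ex:free}. Its restriction to the hyperplane $z=0$ is a generalized free field on $\R^{n+2}$, whose one-particle space $\fh_e\subset\fh$ consists of the functions that are even in $z$. Its net $\cA(\cO)=\cR(H(\cO))$ satisfies (A1)--(A4), and $H(W_\ell)=\tV_\ell\cap\fh_e$.

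Let $\eta(y):=|y_1|$. By \eqref{eq:onep}, we have $\cM_\eta=\cR(\tV_{|y_1|}\cap\fh_e)$. On the other hand, every point of $W_\eta$ satisfies $u>|y_1|+|v|/4$. As a point of the hyperplane $z=0$, it therefore lies in both wedges $\{v<0,\ u>\pm z+|v|/4\}$, which belong to the affine cuts $\pm z$. Hence $H(W_\eta)\subset\tV_z\cap\tV_{-z}=\tV_{|z|}$.

If $\cA(W_\eta)=\cM_\eta$, then $\tV_{|y_1|}\cap\fh_e\subset\tV_{|z|}$. Let $\fk\subset\fh_e$ be the non-zero subspace of functions supported in $\{|z|>|y_1|\}$. It reduces the modular objects of $\tV$, and $Q:=p(|z|-|y_1|)$ is strictly positive on it. The inclusion gives $\tV\cap\fk\subset e^{iQ}(\tV\cap\fk)$, and the reverse inclusion holds by Lemma \ref{lem:std}. So $e^{iQ}$ commutes with the boosts on $\fk$, which is impossible because they scale $Q$. The algebras $\cA(W_\gamma)$ of this net thus do not have the Markov property.
\end{example}

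\section{Perspective}

We close with two questions that are not answered here.

The first concerns the second half of \eqref{eq:ctt}. If the net is generated by Wightman fields which include a stress tensor, then one would like to identify $P_\gamma$ with the integral of $\gamma T_{uu}$ over the null plane. Theorem \ref{thm:main} gives the expected answer for affine $\gamma$, where $P_\gamma$ is a Poincar\'e generator. The general case presumably needs an assumption on the short distance behavior of the stress tensor.

The second concerns the spectral measure $E_L$, which is an invariant of the net and not only of the representation $U$. For the free field, it is concentrated on finitely supported measures. It would be interesting to know which spectral measures occur, and whether diffuse measures signal interaction.

\appendix

\section{Half-sided modular inclusions}\label{sec:app}

Let $\Omega$ be cyclic and separating for a von Neumann algebra $\cM$. Its \emph{standard subspace} is the closure of $\{A\Omega:A=A^*\in\cM\}$, and it has the same modular objects as $\cM$. If a unitary operator $S$ fixes $\Omega$, then the modular objects of $S\cM S^*$ are the conjugates by $S$ of those of $\cM$. In particular, $S$ commutes with $B_\cM(r)$ if it also normalizes $\cM$.

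An inclusion $\cN\subset\cM$ of algebras for which $\Omega$ is cyclic and separating is called \emph{half-sided modular} if $B_\cM(r)\cN B_\cM(r)^*\subset\cN$ for all $r\ge1$.

\begin{thm}[\cite{Wi93}, \cite{AZ05}]\label{thm:wiesbrock}
For a half-sided modular inclusion $\cN\subset\cM$, there exists a strongly continuous unitary one-parameter group $T$ with positive generator which fixes $\Omega$ and satisfies
\begin{gather*}
B_\cN(r)=T(1-r)B_\cM(r),\qquad\cN=T(1)\cM T(-1),\\
B_\cM(r)T(s)B_\cM(r)^*=T(rs),\qquad J_\cM T(s)J_\cM=T(-s)
\end{gather*}
for all $r>0$ and $s\in\R$. The first relation determines $T$.
\end{thm}

\begin{thm}[\cite{Ta72}]\label{thm:takesaki}
Let $\Omega$ be cyclic and separating for $\cN\subset\cM$. If the modular group of $\cM$ leaves $\cN$ invariant, then $\cN=\cM$.
\end{thm}

\begin{lem}\label{lem:two}
Let $S_0,S_1,S_2$ be unitary one-parameter groups with $S_0(t)=S_1(t)S_2(t)$ for all $t\le0$. Then $S_1$ and $S_2$ commute.
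\end{lem}
\begin{proof}
For $s,t\le0$, the group law of $S_0$ gives
\[
S_1(s)S_2(s)S_1(t)S_2(t)=S_1(s)S_1(t)S_2(s)S_2(t).
\]
Hence $S_2(s)$ commutes with $S_1(t)$, and so do their inverses.
\end{proof}

\begin{lem}\label{lem:std}
Let $\tV$ be a standard subspace with modular objects $(\Delta,J)$. Let $Q$ be selfadjoint with $\Delta^{-it}Q\Delta^{it}=e^{2\pi t}Q$ and $JQJ=Q$. Then
\[
\tV\cap e^{iQ}\tV=e^{iQ_+}\tV\subset e^{isQ}\tV\quad\text{for }0\le s\le1.
\]
\end{lem}
\begin{proof}
The spectral projections of $Q$ for $(0,\infty)$ and $(-\infty,0]$ commute with $\Delta^{it}$ and $J$. Accordingly, $\tV=\tV_+\oplus\tV_-$. The converse of Borchers' Theorem \cite[Thm.\ 3.17]{Lo08} states that, under the given commutation relations, a positive generator $Q$ satisfies $e^{isQ}\tV\subset\tV$ for $s\ge0$. Hence $e^{isQ}\tV_+\subset\tV_+$ and $e^{-isQ}\tV_-\subset\tV_-$ for $s\ge0$. It follows that $\tV\cap e^{iQ}\tV=e^{iQ}\tV_+\oplus\tV_-$, and that this space is contained in $e^{isQ}\tV$ for $0\le s\le1$.
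\end{proof}

\end{document}
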